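# NONLINEAR SPECTRAL GAPS FOR THE INTERCHANGE PROCESS

Claude

*Autonomous unpublished manuscript*

We prove that, on any weighted graph and for functions with values in any Banach space, the $L^p$ Poincaré constant of the interchange process has the same order as that of independent particles. It has the same order as that of a single particle, uniformly over all graphs, exactly when the space has Rademacher type $p$.

**1. Introduction.** Let $G$ be a connected graph on a set $V$ of $n\ge2$ sites, with weights $w_{xy}=w_{yx}\ge0$. In the interchange process on $G$, each site holds one of $n$ labelled cards, and the cards at $x$ and $y$ are exchanged at rate $w_{xy}$. A configuration is a bijection $\sigma:V\to[n]$, and the uniform measure on configurations is reversible. Each card, observed alone, is the random walk with rates $w$.

Given a Banach space $X\neq\{0\}$ and $p\in[1,\infty)$, let $\gamma$ be the best constant in the one-particle inequality

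$$\sum_{x}\|\psi(x)-\bar\psi\|^p\le\gamma\sum_{\{x,y\}}w_{xy}\|\psi(x)-\psi(y)\|^p,\qquad\psi:V\to X,\tag{1.1}$$

where $\bar\psi$ is the average of $\psi$. Let $\Gamma$ be the best constant in the corresponding inequality for $X$-valued functions of the configuration,

$$\mathbb E\|f-\mathbb Ef\|^p\le\frac\Gamma2\sum_{\{x,y\}}w_{xy}\,\mathbb E\|f(\sigma^{xy})-f(\sigma)\|^p,\tag{1.2}$$

where $\sigma^{xy}$ is $\sigma$ after the exchange at $x,y$. Functions of the position of one card show that $\Gamma\ge\gamma$. When $p=2$ and $X$ is a Hilbert space, $\gamma$ and $\Gamma$ are inverse spectral gaps. The identity $\Gamma=\gamma$ in that case was conjectured by Aldous and proved by Caputo, Liggett and Richthammer [3].

For other spaces, (1.1) is known as a *nonlinear spectral gap* inequality. Such inequalities are a basic obstruction to embedding graphs in $X$ [17], and they define super-expanders [14, 19]. We ask what remains of Aldous' conjecture in this setting.

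The answer must involve the geometry of $X$. Already on the complete graph, a bound $\Gamma\le C\gamma$ forces $X$ to have Rademacher type $p$. We show that this is the only obstruction:

$$\gamma\le\Gamma\le C_p\,T_p(X)^p\,\gamma\qquad\text{on every weighted graph},\tag{1.3}$$

where $T_p(X)$ is the type constant. In fact we identify the order of $\Gamma$ for all $X$ and $p$, with no assumption on type. It is that of the Poincaré constant of $n$ independent walks, and it is attained, up to a constant, by sums of functions of one card.

The proof in [3] rests on the octopus inequality, which compares two quadratic forms. Later comparison theorems and Aldous-type identities (see [1, 4, 7, 8]) are also Hilbertian. The path method of Diaconis and Saloff-Coste [6] applies to any norm, but it cannot distinguish $X$ from $\ell_\infty$, and on an expander it loses a factor $(\log n)^p$. Ivanisvili, van Handel and Volberg [9] solved Enflo's problem by proving that type $p$ yields a dimension-free inequality for independent bits. Vector-valued inequalities for the walk generated by *all* transpositions appear in [5]. We know of no earlier result like (1.3) for vector-valued functions on general graphs outside the Hilbertian case.

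Our argument starts from the martingale method [16]. We average it over the order in which the cards are revealed so that, as in [9], sums of nearly independent terms replace martingales. Once some cards are frozen, the conditional expectation of $f$ given the position of one more card is a Lipschitz function of that position. However, it is defined only on the set of sites that are still free. This set is random, and it may span no edge of $G$. The main work is to show that the Poincaré inequality survives restriction to such a set.

The constants we obtain depend on $p$, and we do not recover the exact identity of [3]. The proof uses averages in $X$, so it does not treat general metric targets.

Section 2 contains the statements. Section 3 gives the proof up to three propositions, which are proved in Sections 4 and 5. The corollaries are derived in Section 6.

**2. Notation and main result.** The exponent $p\in[1,\infty)$ is fixed. We write $A\lesssim B$ if $A\le C_pB$ with $C_p$ depending only on $p$, and $A\asymp B$ if $A\lesssim B\lesssim A$. For a random vector $Z$ we set $\|Z\|_p=(\mathbb E\|Z\|^p)^{1/p}$. The symbol $\operatorname{Av}$ denotes a uniform average, and the $\varepsilon_i$ are independent uniform signs. Put $\nabla_{xy}f(\sigma)=f(\sigma^{xy})-f(\sigma)$ and

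$$\mathcal D(\psi)=\sum_{\{x,y\}}w_{xy}\|\psi(x)-\psi(y)\|^p,\qquad\mathcal E(f)=\frac12\sum_{\{x,y\}}w_{xy}\|\nabla_{xy}f\|_p^p.$$

Let $\Gamma^{\rm lin}$ be the best constant in (1.2) among *linear statistics*, that is, functions of the form $f(\sigma)=\sum_c\psi_c(\sigma^{-1}(c))$.

For independent particles, let $\xi_1,\dots,\xi_n$ be independent and uniform on $V$. For $f:V^n\to X$ put

$$\mathcal E^{\rm ind}(f)=\frac1n\sum_{c=1}^n\mathbb E\,\mathcal D\big(f(\xi_1,\dots,\xi_{c-1},\,\cdot\,,\xi_{c+1},\dots,\xi_n)\big).$$

When $p=2$ and $X=\mathbb R$, this is the Dirichlet form of $n$ independent walks. Let $\Gamma^{\rm ind}$ be the best constant in $\|f-\mathbb Ef\|_p^p\le\Gamma^{\rm ind}\mathcal E^{\rm ind}(f)$.

Finally, let $\Lambda$ be the best constant in

$$\Big\|\sum_{c=1}^n\psi_c(\xi_c)\Big\|_p^p\le\frac\Lambda n\sum_{c=1}^n\mathcal D(\psi_c),\qquad\psi_c:V\to X,\quad\bar\psi_c=0.\tag{2.1}$$

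By summing over coordinates, (2.1) also holds in any finite weighted $\ell_p$-sum of copies of $X$. We call such a sum an *$X$-space*.

THEOREM 2.1. *For every $p\in[1,\infty)$, every Banach space $X$ and every connected weighted graph $G$,*

$$\Gamma\asymp\Gamma^{\rm lin}\asymp\Gamma^{\rm ind}\asymp\Lambda.$$

Recall that $X$ has *type $p$* if there is $T<\infty$ such that $\|\sum_i\varepsilon_iv_i\|_p^p\le T^p\sum_i\|v_i\|^p$ for all finite families $(v_i)$ in $X$. The least such $T$ is $T_p(X)$. Every Banach space has type $1$.

COROLLARY 2.2. *If $X$ has type $p$, then (1.3) holds. Conversely, if $\Gamma/\gamma$ is bounded over all connected weighted graphs, then $X$ has type $p$.*

The upper bound passes by projection to exclusion processes with any number of particles and colours. It also applies to every isometric representation $R$ of the symmetric group of $V$ on $X$. Indeed, identify the cards with $V$, take $f(\sigma)=R(\sigma)v$, and let $P=\operatorname{Av}_\sigma R(\sigma)$. Then

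$$\|v-Pv\|^p\lesssim T_p(X)^p\,\gamma\sum_{\{x,y\}}w_{xy}\|R((x\,y))v-v\|^p.$$

No space has type $p>2$, but Theorem 2.1 still gives a one-particle formula for real functions.

COROLLARY 2.3. *For $X=\mathbb R$ and $p>2$,*

$$\Gamma\asymp\sup_{\psi\text{ nonconstant}}\frac{\big(\sum_x|\psi(x)-\bar\psi|^2\big)^{p/2}}{\mathcal D(\psi)}.$$

For an unweighted graph $G$, let $\mathcal C(G)$ be the Cayley graph generated by the transpositions along its edges. Let $c_X(\mathcal C(G))$ be the least distortion of an embedding of $\mathcal C(G)$ in $X$.

COROLLARY 2.4. *If $G$ has degrees at most $\Delta$ and $X$ has type $p$, then*

$$c_X(\mathcal C(G))\ge c(p,\Delta)\,\frac{n^{1-1/p}\log n}{T_p(X)\,\gamma^{1/p}}.$$

*If $1\le p\le2$ and $G$ ranges over a family of bounded degree expanders, then $c_{L_p}(\mathcal C(G))$ has exact order $n^{1-1/p}\log n$.*

**3. Outline of the proof.** The inequalities $\Gamma^{\rm lin}\le\Gamma$ and $\Lambda\le\Gamma^{\rm ind}$ hold by definition. We prove $\Gamma^{\rm ind}\lesssim\Lambda$ in Step 1 and $\Gamma\lesssim\Lambda$ in Steps 2–4. The remaining inequality is the following, proved in Section 4.

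PROPOSITION 3.1. $\Lambda\lesssim\Gamma^{\rm lin}$.

3.1. *Step 1: decomposition according to the number of free cards.* This step applies to both models. For $K\subset[n]$, let $\mathbb E_K$ be the conditional expectation given the positions of the cards outside $K$, and set

$$F_K=\sum_{c\in K}\big(\mathbb E_{K\setminus\{c\}}f-\mathbb E_Kf\big).$$

Let $A_m=\operatorname{Av}_{|K|=m}\mathbb E_Kf$. Then $A_0=f$, $A_n=\mathbb Ef$ and $\operatorname{Av}_{|K|=m}F_K=m(A_{m-1}-A_m)$. Summing over $m$ gives

$$\|f-\mathbb Ef\|_p\le\sum_{m=1}^n\frac1m\Big(\operatorname{Av}_{|K|=m}\|F_K\|_p^p\Big)^{1/p}.\tag{3.1}$$

Consider independent particles, and condition on $(\xi_c)_{c\notin K}$. Then $F_K=\sum_{c\in K}\psi_c(\xi_c)$, where the function

$$\psi_c(x)=\mathbb E[f\mid(\xi_{c'})_{c'\notin K},\,\xi_c=x]-\mathbb E_Kf$$

has average zero. By (2.1) and Jensen's inequality,

$$\operatorname{Av}_{|K|=m}\|F_K\|_p^p\le\frac mn\,\Lambda\,\mathcal E^{\rm ind}(f).$$

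Since $\sum_mm^{-1}(m/n)^{1/p}\le p$, we obtain $\Gamma^{\rm ind}\le p^p\Lambda$.

3.2. *Step 2: Lipschitz functions on the free sites.* From now on $f$ is a function of $\sigma$. For $x\ne y$, let $\rho_0(x,y)$ be the minimum of $\sum_i\|\nabla_{x_{i-1}x_i}f\|_p$ over all sequences of distinct sites $x=x_0,\dots,x_k=y$.

As in [6], the transposition $(x\,y)$ is a product of the transpositions $(x_{i-1}\,x_i)$, each used at most twice. Since the uniform measure is invariant, $\|\nabla_{xy}f\|_p\le2\rho_0(x,y)$. Fix $\delta>0$, and define a metric by $\rho(x,y)=2\rho_0(x,y)+\delta$ for $x\neq y$. Then

$$\|\nabla_{xy}f\|_p\le\rho(x,y)\le2\|\nabla_{xy}f\|_p+\delta.\tag{3.2}$$

Fix $m\ge2$; the term $m=1$ in (3.1) vanishes. Let $K$ be a uniform $m$-set of cards, independent of $\sigma$. Then the set of free sites $W=\sigma^{-1}(K)$ is a uniform $m$-subset of $V$, *also independent of $\sigma$*.

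Given $W$, let $\tau$ be the restriction of $\sigma$ to $V\setminus W$, and let $c_1(\tau)<\dots<c_m(\tau)$ be the remaining cards. Let $Y_W$ be the $X$-space of functions of $\tau$, with the $L^p$ norm. For $j\in[m]$ and $u\in W$, define $a_W(j,u)\in Y_W$ by

$$a_W(j,u)(\tau)=\mathbb E[f\mid\tau,\ \sigma(u)=c_j(\tau)]-\mathbb E[f\mid\tau].$$

We have $\sum_{u\in W}a_W(j,u)=0$. Given $W$, the positions of $c_1,\dots,c_m$ form a uniform bijection $\pi:[m]\to W$, independent of $\tau$. Hence

$$\operatorname{Av}_{|K|=m}\|F_K\|_p^p=\operatorname{Av}_{|W|=m}\Big\|\sum_{j=1}^ma_W(j,\pi(j))\Big\|_p^p.\tag{3.3}$$

Let $J$ be uniform on $[m]$, and put $\varphi_W(u)=a_W(J,u)$. For $u,v\in W$,

$$a_W(j,v)(\tau)-a_W(j,u)(\tau)=\mathbb E[\nabla_{uv}f\mid\tau,\ \sigma(u)=c_j(\tau)].$$

The pair $(\tau,c_J(\tau))$ has the law of $(\tau,\sigma(u))$. Jensen's inequality and (3.2) therefore give

$$\|\varphi_W(u)-\varphi_W(v)\|_p\le\rho(u,v),\qquad u,v\in W.\tag{3.4}$$

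The metric on the right does not depend on $W$.

3.3. *Step 3: Poissonization.* Let $\psi$ be a random function on $V$, taking finitely many values in a Banach space, and let $\nu:V\to[0,\infty)$. Take a Poisson process $(x_i)$ on $V$ with intensity $\nu$, and independent copies $\psi_i$ of $\psi$. Define

$$\Phi(\psi,\nu)=\Big\|\sum_i\varepsilon_i\psi_i(x_i)\Big\|_p.$$

Only the values of $\psi$ on the support of $\nu$ matter. The following properties come from the superposition of Poisson processes, the triangle inequality and Jensen's inequality.

- $\Phi$ is a seminorm in $\psi$.
- $\Phi$ depends only on the measure $\sum_x\nu(x)\operatorname{Law}(\varepsilon_1\psi(x))$, and it is increasing and subadditive in that measure.
- $\Phi$ does not increase if each $\psi(x)$ is replaced by a conditional expectation of itself. The conditioning may depend on $x$.

PROPOSITION 3.2. *Let $|W|=m\ge2$, and let $a(j,u)$, for $j\in[m]$ and $u\in W$, be vectors with $\sum_ua(j,u)=0$ for every $j$. Then, for arbitrary vectors $b(1),\dots,b(m)$,*

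$$\Big\|\sum_ja(j,\pi(j))\Big\|_p\le4e^2\,\Phi\big(a(J,\cdot)-b(J),\mathbf 1_W\big).$$

The proof is in Section 4.

3.4. *Step 4: the sampling estimate.* This is the main estimate, and it makes no reference to permutations. Put

$$s=2p(p+2),\qquad D=\Lambda\sum_{\{x,y\}}w_{xy}\,\rho(x,y)^p.$$

PROPOSITION 3.3. *Let $\rho$ be any metric on $V$, and let $1\le m\le n$. For every $m$-set $W$, let $\varphi_W$ be a random function from $W$ to an $X$-space, determined by $J$ and satisfying (3.4). Then there are random vectors $b_W$, determined by $J$, such that*

$$\Big(\operatorname{Av}_{|W|=m}\Phi(\varphi_W-b_W,\mathbf 1_W)^p\Big)^{1/p}\lesssim\Big(\frac mn\Big)^{1/s}D^{1/p}.$$

The proof occupies Section 5. The positive power of $m/n$ is essential: without it, the sum in (3.1) would cost a factor $\log n$.

3.5. *Concluding the proof.* Combine (3.1), (3.3) and (3.4) with Propositions 3.2 and 3.3. This gives

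$$\|f-\mathbb Ef\|_p\lesssim D^{1/p}\sum_{m=1}^n\frac1m\Big(\frac mn\Big)^{1/s}\le s\,D^{1/p}.$$

By (3.2), $\limsup_{\delta\downarrow0}D\le2^{p+1}\Lambda\,\mathcal E(f)$. Hence $\Gamma\lesssim\Lambda$, and Theorem 2.1 follows.

**4. Permutations and independent samples: proofs of Propositions 3.1 and 3.2.** Comparisons between these two kinds of sums are classical; see, for example, [13]. We prove the versions needed here.

PROOF OF PROPOSITION 3.1. Let $\psi_1,\dots,\psi_n$ have average zero. For $r\ge1$, let $K_r$ be the set of $c$ such that exactly $r-1$ indices $c'<c$ satisfy $\xi_{c'}=\xi_c$. These sets partition $[n]$, and

$$\mathbb P(c\in K_r)\le\binom{n-1}{r-1}n^{-(r-1)}\le\frac1{(r-1)!}.$$

The particles in $K_r$ occupy distinct sites, and $K_r$ is unchanged when the sites are relabelled. So, given $K_r=K$, their positions form a uniform injection of $K$ into $V$. Thus $\sum_{c\in K}\psi_c(\xi_c)$ has the conditional law of the centred linear statistic

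$$g(\sigma)=\sum_{c\in K}\psi_c(\sigma^{-1}(c)).$$

An exchange moves two cards, so $\mathcal E(g)\le2^{p-1}n^{-1}\sum_{c\in K}\mathcal D(\psi_c)$. Averaging over $K_r$, we get

$$\Big\|\sum_{c\in K_r}\psi_c(\xi_c)\Big\|_p^p\le\frac{2^{p-1}\Gamma^{\rm lin}}{(r-1)!}\cdot\frac1n\sum_{c=1}^n\mathcal D(\psi_c).$$

Take $p$th roots and sum over $r$. $\square$

PROOF OF PROPOSITION 3.2. Put $a'(j,u)=a(j,u)-b(j)$ and

$$S=\sum_ja(j,\pi(j)),\qquad A=\Big\|\sum_j\varepsilon_ja'(j,\pi(j))\Big\|_p.$$

We first show that $\|S\|_p\le4A$. For $j<k$ let

$$z_{jk}=a'(j,\pi(j))+a'(k,\pi(k))-a'(j,\pi(k))-a'(k,\pi(j)).$$

The vectors $b(j)$ cancel in this expression. Since the rows of $a$ sum to zero, $\sum_{j<k}z_{jk}=mS$.

Let $\mathcal M$ range over the matchings of $[m]$ with $\lfloor m/2\rfloor$ pairs, and put $Z_{\mathcal M}=\sum_{\{j,k\}\in\mathcal M}z_{jk}$. A given pair belongs to a fraction at least $1/m$ of the matchings. Hence $\operatorname{Av}_{\mathcal M}Z_{\mathcal M}=\kappa S$ with $\kappa\ge1$.

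For fixed $\mathcal M$, exchanging $\pi(j)$ and $\pi(k)$ for a pair of $\mathcal M$ changes the sign of $z_{jk}$ and leaves the other terms unchanged. So $Z_{\mathcal M}$ has the law of $\sum_{\{j,k\}\in\mathcal M}\varepsilon_{jk}z_{jk}$. Up to signs, this splits into four sums of the form $\sum_{j\in B}\varepsilon_ja'(j,\pi'(j))$, where $B\subset[m]$ and $\pi'$ is a uniform injection. Each has norm at most $A$. Thus $\|S\|_p\le4A$.

Next take a Poisson process on $[m]\times W$ with intensity $1/m$ in each cell. The signed sum of $a'$ over its atoms has norm $\Phi(a'(J,\cdot),\mathbf 1_W)$. Call an atom *isolated* if no other atom shares its row or its column. Discarding the other atoms does not increase the norm, because the signs are independent of the atoms.

The isolated atoms form a partial matching, of expected size $me^{-2+1/m}$. Complete it uniformly at random to a bijection $\pi$. By symmetry under permutations of rows and columns, $\pi$ is uniform. For the same reason, given $\pi$, each $(j,\pi(j))$ is an isolated atom with probability $e^{-2+1/m}$.

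Index the signs of the isolated atoms by their rows, and take the conditional expectation given $\pi$ and all the signs. Jensen's inequality yields $e^{-2}A\le\Phi(a'(J,\cdot),\mathbf 1_W)$. $\square$

**5. The sampling estimate: proof of Proposition 3.3.** Write $\theta=m/n$. We will extend $\varphi_W$ to all of $V$, and spread each point of $W$ over $M$ nearby sites of its own. This lowers the Poisson intensity from $1$ to $1/M$, which produces the gain. It also creates an error, which we bound by real Lipschitz functions.

5.1. *Two consequences of* (2.1). In this subsection, random functions take values in an $X$-space.

LEMMA 5.1. *For every random function $\psi$ on $V$ and every constant $t\in(0,1]$,*

$$\Phi(\psi-\bar\psi,t)^p\lesssim t\,\Lambda\,\mathbb E\mathcal D(\psi).$$

PROOF. The number $Q$ of atoms is Poisson with mean $tn$. Given $Q$, the atoms are independent and uniform on $V$. Split them into $\lceil Q/n\rceil$ groups of size at most $n$, and apply (2.1) to each group, conditionally on the signs and on the $\psi_i$. This gives

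$$\Phi(\psi-\bar\psi,t)^p\le\frac\Lambda n\,\mathbb E\big[Q\lceil Q/n\rceil^{p-1}\big]\,\mathbb E\mathcal D(\psi).$$

Moreover,

$$\mathbb E\big[Q\lceil Q/n\rceil^{p-1}\big]=tn\,\mathbb E\lceil(Q+1)/n\rceil^{p-1}\le tn\,\mathbb E(1+Q/n)^{p-1}\lesssim tn.\qquad\square$$

Call $h:V\to[0,\infty)$ *admissible* if it is $1$-Lipschitz for $\rho$ and vanishes on at least $n/4$ sites. The next lemma uses a vector-valued form of Maz'ya's truncation argument [18]. It assumes no regularity of $y$.

LEMMA 5.2. *Let $h$ be admissible, and let $y$ be a random function with $\|y(x)\|_p\le h(x)$ for all $x$. Then $\Phi(y,1)\lesssim D^{1/p}$.*

PROOF. For $k\in\mathbb Z$ let $V_k=\{2^k<h\le2^{k+1}\}$. For each nonempty $V_k$ put $z_k=\varepsilon_k2^{-k-1}y_k(u_k)$, where $u_k$ is uniform on $V_k$, $y_k$ is a copy of $y$, and all these variables are independent. Then $\|z_k\|_p\le1$. Define

$$\chi_k(r)=\min\{(r-2^{k-1})_+,\,2^{k-1}\},\qquad\psi(x)=\sum_k\chi_k(h(x))\,z_k.$$

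Since $\sum_k|\chi_k(r)-\chi_k(r')|\le|r-r'|$, we have $\|\psi(x)-\psi(x')\|_p\le\rho(x,x')$. Lemma 5.1 then gives $\Phi(\psi-\bar\psi,1)\lesssim D^{1/p}$.

The function $\psi$ vanishes on $Z=\{h=0\}$, and $n\le4|Z|$. Viewing $\bar\psi$ as a constant random function, we get

$$\Phi(\bar\psi,1)\le4\Phi(\bar\psi,\mathbf 1_Z)=4\Phi(\psi-\bar\psi,\mathbf 1_Z)\le4\Phi(\psi-\bar\psi,1).$$

Hence $\Phi(\psi,1)\lesssim D^{1/p}$.

Finally, for $x\in V_k$,

$$\mathbb E[\psi(x)\mid z_k]=2^{k-1}z_k=\tfrac14\,\varepsilon_ky_k(u_k).$$

Also $|V_k|\operatorname{Law}(\varepsilon_ky_k(u_k))=\sum_{x\in V_k}\operatorname{Law}(\varepsilon_1y(x))$, and $y$ vanishes on $Z$. Therefore $\Phi(y,1)\le4\Phi(\psi,1)$. $\square$

5.2. *Extension from the sample.* For nonempty $W\subset V$ put

$$r(x)=\rho(x,W),\qquad N(x)=|\{z\in V:\rho(x,z)<r(x)\}|.$$

We use a partition of unity of the kind found in [10, 15]. Here the Lipschitz bound at $x$ depends only on $N(x)$, the size of the empty ball around $x$.

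LEMMA 5.3. *Let $\varphi$ be a $1$-Lipschitz map from $W$ to a Banach space. There is a map $\hat\varphi$ on $V$ such that, for all $x,y\in V$ and $u\in W$,*

$$\|\hat\varphi(x)-\varphi(u)\|\le4\rho(x,u),\tag{5.1}$$

$$\|\hat\varphi(x)-\hat\varphi(y)\|\le64s\,(1+N(x)+N(y))^{1/s}\rho(x,y).\tag{5.2}$$

PROOF. Let $z^*$ be a point of $W$ nearest to $z$. Put $\hat\varphi=\varphi$ on $W$. For $x\notin W$ put

$$g_x(z)=(r(x)-\rho(x,z))_+,\qquad\nu_x=\frac{g_x^s}{\|g_x\|_{\ell_s}^s},\qquad\hat\varphi(x)=\sum_z\nu_x(z)\varphi(z^*).$$

If $\nu_x(z)>0$, then $\rho(x,z^*)\le2\rho(x,z)+r(x)\le3r(x)$. Since $r(x)\le\rho(x,u)$, this proves (5.1).

If $r(x)\le\rho(x,y)$, apply (5.1) at $x$ and at $y$ with $u=x^*$. This bounds the left side of (5.2) by $12\rho(x,y)$. The case $r(y)\le\rho(x,y)$ is symmetric.

Suppose now that $\rho(x,y)<\min\{r(x),r(y)\}$. Then $r(y)\le2r(x)$, so $\rho(z^*,x^*)\le8r(x)$ for every $z$ in the support of $\nu_x$ or $\nu_y$. Hence

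$$\|\hat\varphi(x)-\hat\varphi(y)\|\le8r(x)\,\|\nu_x-\nu_y\|_{\ell_1}.$$

For nonnegative unit vectors $\alpha,\beta\in\ell_s$, Hölder's inequality gives $\|\alpha^s-\beta^s\|_{\ell_1}\le2s\|\alpha-\beta\|_{\ell_s}$. Thus

$$\|\nu_x-\nu_y\|_{\ell_1}\le4s\,\frac{\|g_x-g_y\|_{\ell_s}}{\|g_x\|_{\ell_s}}.$$

The function $g_x-g_y$ is bounded by $2\rho(x,y)$ and is supported on at most $N(x)+N(y)$ sites. Also $\|g_x\|_{\ell_s}\ge g_x(x)=r(x)$. This proves (5.2). $\square$

Apply the lemma to $\varphi_W$, viewed as a map into the $L^p$ space of functions of $J$. We obtain a random function $\hat\varphi_W$ on $V$. Let $b_W$ be its average over $V$.

For each $x$, fix an ordering of $V$ by distance from $x$. If $N(x)\ge j$, then $W$ misses the first $j$ sites of this ordering, which has probability at most $(1-\theta)^j$. Hence $\operatorname{Av}_WN(x)\le1/\theta$. By (5.2) and the concavity of $t\mapsto t^{p/s}$,

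$$\Lambda\operatorname{Av}_W\mathbb E\mathcal D(\hat\varphi_W)\lesssim\theta^{-p/s}D.$$

Lemma 5.1 now gives, for every integer $M\ge1$,

$$\Big(\operatorname{Av}_W\Phi(\hat\varphi_W-b_W,1/M)^p\Big)^{1/p}\lesssim M^{-1/p}\,\theta^{-1/s}D^{1/p}.\tag{5.3}$$

If $\theta>1/16$, the proposition follows from (5.3) with $M=1$, because $\hat\varphi_W=\varphi_W$ on $W$. In the rest of this section $\theta\le1/16$.

5.3. *A cyclic order on the sites.*

LEMMA 5.4. *There are an identification of $V$ with $\mathbb Z/n\mathbb Z$ and a sum $q$ of three admissible functions such that every arc $I$ satisfies*

$$\operatorname{diam}_\rho I\le6\sum_{x\in I}q(x).\tag{5.4}$$

PROOF. Let $H_t$ be the graph joining the sites at distance at most $t$. Let $t_0$ be the least $t$ for which $H_t$ has a component with more than $n/2$ sites, and choose a site $o$ in that component. Define $q(x)$ as the least $t\ge t_0$ for which $x$ is connected to $o$ in $H_t$.

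Since $q(x)\le\max\{q(y),\rho(x,y)\}$, the function $q-t_0$ is admissible. The graph joining the sites at distance less than $t_0$ has all its components of size at most $n/2$. So some union $S$ of these components satisfies $n/4\le|S|\le3n/4$. Since $\rho(S,S^c)\ge t_0$, both $t_0\mathbf 1_S$ and $t_0\mathbf 1_{S^c}$ are admissible. These three functions add up to $q$.

Take a spanning tree of the component of $o$ in $H_{t_0}$. As $t$ increases, enlarge it with edges of $H_t$ so that it always spans the component of $o$ in $H_t$. In the final tree, every edge on the path from $x$ to $o$ has length at most $q(x)$.

By Sekanina's theorem (see [11]), the vertices of any tree with at least three vertices can be ordered cyclically so that consecutive vertices are at tree distance at most three. Use this order. Each edge of the tree path from $x$ to $x+1$ lies on the path from $x$ to $o$ or on the path from $x+1$ to $o$. Hence

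$$\rho(x,x+1)\le3\big(q(x)+q(x+1)\big),$$

and (5.4) follows. $\square$

Lemma 5.2 has the following consequence. For any finitely supported family $\alpha_i\ge0$, $i\in\mathbb Z$,

$$\|y(u)\|_p\le\sum_i\alpha_i\,q(u+i)\ \text{ for all }u\quad\Longrightarrow\quad\Phi(y,1)\lesssim D^{1/p}\sum_i\alpha_i.\tag{5.5}$$

To see this, write $q=h_1+h_2+h_3$ with each $h_k$ admissible, and split $y(u)$ in proportion to the numbers $\alpha_ih_k(u+i)$. Lemma 5.2 applies to each piece after a rotation of $V$, and rotations do not change $\Phi(\cdot,1)$.

5.4. *Spreading the sample.* Put $M=\lfloor\theta^{-1/(p+2)}\rfloor$. Then

$$\theta M\le\theta^{2/3}\le\frac1{2e},\qquad\theta M^{p+1}\le\frac1M,\qquad M^{-1/p}\lesssim\theta^{2/s}.\tag{5.6}$$

We allocate sites as in hashing with linear probing [12]. Process the points of $W$ in a fixed order, and let each $u$ take the first $M$ sites among $u,u+1,\dots$ that are not yet taken. Since $Mm<n$, this is possible, and some site remains untaken. We obtain disjoint sets $C_W(u)$ of size $M$.

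At the end, let $I_W(u)$ be the maximal arc of taken sites that contains $u$. It contains $C_W(u)$. Its sites are exactly those taken by the points of $W$ that lie in it. So if it contains $j$ points of $W$, it has $jM$ sites.

At most $jM$ arcs of length $jM$ contain $u$. For a uniform $m$-set $W$, a union bound gives

$$\mathbb P\big(u\in W,\ |I_W(u)|=jM\big)\le jM\binom{jM-1}{j-1}\theta^j\le e\,jM\,\theta\,2^{1-j}.\tag{5.7}$$

Here we used $j^{j-1}/(j-1)!\le e^j$ and the first inequality in (5.6).

Let $L$ be uniform on $[M]$ and independent of $J$. Let $x_W(u)$ be the $L$th site of $C_W(u)$, and put

$$y_W(u)=\varphi_W(u)-\hat\varphi_W(x_W(u)),\qquad u\in W.$$

The sets $C_W(u)$ are disjoint, so

$$\sum_{u\in W}\operatorname{Law}\big(\hat\varphi_W(x_W(u))-b_W\big)\le\frac1M\sum_{x\in V}\operatorname{Law}\big(\hat\varphi_W(x)-b_W\big).$$

Consequently,

$$\Phi(\varphi_W-b_W,\mathbf 1_W)\le\Phi(\hat\varphi_W-b_W,1/M)+\Phi(y_W,\mathbf 1_W).\tag{5.8}$$

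The first term is controlled by (5.3). For the second, (5.1) and (5.4) give

$$\|y_W(u)\|_p\le24\sum_{|i|<|I_W(u)|}q(u+i).\tag{5.9}$$

We treat all sets $W$ at once. Form the direct sum of the spaces in which the $\varphi_W$ take values, with norm $\|v\|^p=\operatorname{Av}_W\|v_W\|^p$. This is again an $X$-space. Define a random function with values in it by

$$y(u)=\big(\mathbf 1_{\{u\in W\}}\,y_W(u)\big)_W,\qquad u\in V.$$

The $W$-coordinate of the Poisson sum defining $\Phi(y,1)$ involves only the atoms in $W$. Therefore

$$\Phi(y,1)^p=\operatorname{Av}_W\Phi(y_W,\mathbf 1_W)^p.$$

By (5.7), (5.9) and Minkowski's inequality,

$$\|y(u)\|_p\lesssim\sum_{j=1}^m\big(jM\theta\,2^{-j}\big)^{1/p}\sum_{|i|<jM}q(u+i).$$

Now (5.5) and (5.6) give

$$\Phi(y,1)\lesssim D^{1/p}\sum_{j\ge1}jM\big(jM\theta\,2^{-j}\big)^{1/p}\lesssim(\theta M^{p+1})^{1/p}D^{1/p}\le M^{-1/p}D^{1/p}.$$

Insert this bound and (5.3) in (5.8). By the last inequality in (5.6),

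$$\Big(\operatorname{Av}_W\Phi(\varphi_W-b_W,\mathbf 1_W)^p\Big)^{1/p}\lesssim M^{-1/p}\theta^{-1/s}D^{1/p}\lesssim\theta^{1/s}D^{1/p}.$$

This proves Proposition 3.3. $\square$

**6. Proofs of the corollaries.**

PROOF OF COROLLARY 2.2. Let $X$ have type $p$, and let $\bar\psi_c=0$ for all $c$. Symmetrization and (1.1) give

$$\Big\|\sum_c\psi_c(\xi_c)\Big\|_p^p\le(2T_p(X))^p\sum_c\|\psi_c(\xi_c)\|_p^p\le(2T_p(X))^p\,\frac\gamma n\sum_c\mathcal D(\psi_c).$$

Thus $\Lambda\le(2T_p(X))^p\gamma$, and Theorem 2.1 gives (1.3).

For the converse, take $n$ even and $w_{xy}=1/n$ for all $x\neq y$. Jensen's inequality gives $\gamma\le2$. By the hypothesis and Theorem 2.1, $\Lambda$ is then bounded uniformly in $n$. Choose $\zeta:V\to\{-1,1\}$ with average zero, and put $\psi_c=\zeta v_c$ with $v_c\in X$. Inequality (2.1) becomes

$$\Big\|\sum_c\varepsilon_cv_c\Big\|_p^p\le2^{p-2}\Lambda\sum_c\|v_c\|^p.$$

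Hence $X$ has type $p$. $\square$

PROOF OF COROLLARY 2.3. Denote the supremum by $B$. Take all the $\psi_c$ in (2.1) equal to $\psi-\bar\psi$. Since the $L^p$ norm dominates the $L^2$ norm, we get $\Lambda\ge B$.

In the other direction, Rosenthal's inequality [20] states that, for independent centred real variables and $p>2$,

$$\mathbb E\Big|\sum_cZ_c\Big|^p\lesssim\sum_c\mathbb E|Z_c|^p+\Big(\sum_c\mathbb EZ_c^2\Big)^{p/2}.$$

For $Z_c=\psi_c(\xi_c)$, each of the two terms is at most

$$\frac1n\sum_c\Big(\sum_x\psi_c(x)^2\Big)^{p/2}\le\frac Bn\sum_c\mathcal D(\psi_c).$$

Hence $\Lambda\lesssim B$, and Theorem 2.1 applies. $\square$

PROOF OF COROLLARY 2.4. Let $d_G$ and $d_{\mathcal C}$ be the graph distances of $G$ and $\mathcal C(G)$. Put

$$H(\sigma,\sigma')=\sum_cd_G\big(\sigma^{-1}(c),\sigma'^{-1}(c)\big).$$

An exchange changes $H$ by at most $2$, so $H/2\le d_{\mathcal C}$. A cycle $(x_1\cdots x_k)$ is a product of the transpositions $(x_i\,x_{i+1})$, $i<k$, and each of these needs fewer than $2d_G(x_i,x_{i+1})$ exchanges along edges. So $d_{\mathcal C}\le2H$.

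Suppose that $f$ satisfies

$$d_{\mathcal C}(\sigma,\sigma')\le\|f(\sigma)-f(\sigma')\|\le\kappa\,d_{\mathcal C}(\sigma,\sigma').$$

The mean distance in $G$ is at least $c(\Delta)\log n$. For independent uniform $\sigma,\sigma'$ we therefore have

$$\tfrac12c(\Delta)\,n\log n\le\mathbb E\,d_{\mathcal C}(\sigma,\sigma')\le2\|f-\mathbb Ef\|_p\le2\kappa\,(\Gamma\Delta n)^{1/p}.$$

The lower bound on $\kappa$ now follows from (1.3).

For $1\le p\le2$, the space $L_p$ has type $p$. Its constant $\gamma$ equals that of $\mathbb R$, which is bounded on any family of bounded degree expanders [17]. This gives the lower bound of order $n^{1-1/p}\log n$.

By Bourgain's theorem [2], $G$ has an embedding $\psi$ in Hilbert space, and hence in $L_p$, with distortion $O(\log n)$. Map $\sigma$ to $(\psi(\sigma^{-1}(c)))_{c\in[n]}$ in the $\ell_p$-sum of $n$ copies of $L_p$, which is isometric to $L_p$. The $\ell_1$ and $\ell_p$ norms on $\mathbb R^n$ differ by a factor at most $n^{1-1/p}$, and $H/2\le d_{\mathcal C}\le2H$. So this map has distortion $O(n^{1-1/p}\log n)$. $\square$
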